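\documentclass[10pt,centertags]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\var}{\varepsilon}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{A Cheeger--M\"uller theorem for eta invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We give a combinatorial formula for the real-valued Atiyah--Patodi--Singer rho invariant of an arbitrary unitary flat bundle on a closed oriented manifold of odd dimension. The invariant is a Ces\`aro mean of twisted signatures of a single manifold with boundary, which is built from a triangulation by reflections. It follows that the rho invariants of a PL manifold are bounded linearly in the rank and in the number of simplices, which answers a question of Lim and Weinberger. We obtain corresponding formulas for equivariant eta invariants, for Cheeger--Gromov invariants and for Bismut--Cheeger eta forms.
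\end{abstract}
\maketitle

{\bf Keywords:} Eta invariant; eta form; flat bundle; signature; triangulation.

{\bf 2020 Mathematics Subject Classification:} 58J28, 57Q20, 57R20, 58J20.

\tableofcontents

\setcounter{section}{-1}

\section{Introduction}

Let $M$ be a closed oriented Riemannian manifold of odd dimension $d=2l-1$, and let $\alpha$ be a unitary flat bundle of rank $n$ on $M$. Atiyah, Patodi and Singer \cite{APS2} measured the spectral asymmetry of the odd signature operator with coefficients in $\alpha$ by a real number $\eta(M;\alpha)$. They showed that the rho invariant
\begin{align}
\rho_\alpha(M)=\eta(M;\alpha)-n\,\eta(M;\C)
\end{align}
does not depend on the metric. If $M=\partial Y$ and $\alpha$ extends to a unitary flat bundle on $Y$, they proved that
\begin{align}\label{eAPS}
\rho_\alpha(M)=n\sign(Y)-\sign(Y;\alpha).
\end{align}

Bismut--Cheeger \cite{BC} and Dai \cite{Dai} described the eta invariant of a fibered manifold by means of eta forms. The functoriality of these forms was proved by Bunke--Ma \cite{BM} for flat bundles and by Liu \cite{Liu} in the presence of a compact group. Liu--Ma \cite{LM1,LM2} proved localization formulas for them. These theorems relate eta forms to other eta forms and, when the base is a point, to eta invariants of closed manifolds. They leave open what these numbers are. For the other classical spectral invariant of a flat bundle, the analytic torsion, the answer is the theorem of Cheeger \cite{Ch} and M\"uller \cite{Mu}: it can be read off from a triangulation.

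For $\rho_\alpha$ there are partial answers. Formula (\ref{eAPS}) determines it when a multiple of $(M,\alpha)$ bounds, for example when the holonomy is finite. In general no multiple bounds. Neumann \cite{Ne} treated bundles related to infinite cyclic coverings. The class of $\rho_\alpha$ modulo $\Z$ is given by the index theorem for flat bundles \cite{APS3}. Operator algebraic interpretations were found by Douglas--Hurder--Kaminker \cite{DHK}, Higson--Roe \cite{HR} and Antonini--Azzali--Skandalis \cite{AAS}.

The $L^2$ rho invariant of Cheeger--Gromov \cite{CG} is better understood. Chang and Weinberger \cite{CW} defined it topologically, by embedding the fundamental group in an acyclic group. Building on this, Cha \cite{Cha} in dimension three and Lim--Weinberger \cite{LW} in general bounded it linearly by the number of simplices of a triangulation; see also \cite{CL}. A finite dimensional representation need not extend to an acyclic group, and Lim and Weinberger state the corresponding bound for $\rho_\alpha$ as a problem they could not solve \cite[Introduction]{LW}.

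In this paper we give a formula for the real number $\rho_\alpha(M)$ in terms of a triangulation, for all $M$ and $\alpha$. To our knowledge no such formula was available.

Let $M$ now be a closed oriented PL manifold of dimension $d=2l-1$, with a PL triangulation $K$. Put $m=d+1$. In the handle decomposition given by $K$, let $D_i$ be the union of the handles of index $i-1$, for $1\le i\le m$. Take one copy of $M\times[0,1]$ for each subset $S\subset\{1,\dots,m\}$. Whenever two subsets differ by the single element $i$, glue the two copies along $D_i\times\{1\}$. We obtain a compact oriented $2l$-manifold $W$, whose boundary consists of $2^m$ copies of $\pm M$.

Since $D_i$ is a disjoint union of balls, $\alpha$ is trivial over $D_i$. Hence there is a flat bundle $\alpha_i$ on $W$ which equals $\alpha$ on the copies with $i\in S$ and is trivial on the others.

\begin{defn}
For $N\ge1$, set
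\begin{align}\label{eN}
\rho^N_\alpha(K)=\frac1{N^{m-1}}\sum_{0\le k_2,\dots,k_m<N}
\frac{\sign\big(W;\alpha_1\otimes\alpha_2^{\otimes k_2}\otimes\cdots\otimes\alpha_m^{\otimes k_m}\big)}{n^{k_2+\cdots+k_m}}.
\end{align}
Let $b(K)$ be $2^l$ times the number of $(l-1)$-simplices of the barycentric subdivision of $K$.
\end{defn}

Each numerator in (\ref{eN}) is the signature of a finite Hermitian matrix, determined by $K$ and by the holonomy of $\alpha$. The proof of our first theorem uses no analysis.

\begin{thm}\label{tA}
The limit $\rho^{\mathrm{c}}_\alpha(M)=\lim_{N\to\infty}\rho^N_\alpha(K)$ exists and depends only on the oriented PL manifold $M$ and on $\alpha$. It satisfies (\ref{eAPS}) whenever $(M,\alpha)$ bounds in the PL category. Moreover,
\begin{align}\label{eerr}
|\rho^{\mathrm{c}}_\alpha(M)|\le n\,b(K),\qquad
|\rho^{\mathrm{c}}_\alpha(M)-\rho^N_\alpha(K)|\le\frac{2^{m}\,n\,b(K)}{N}.
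\end{align}
\end{thm}

Our main result identifies the combinatorial invariant with the spectral one.

\begin{thm}\label{tB}
For every closed oriented smooth manifold $M$ of odd dimension and every unitary flat bundle $\alpha$ on $M$,
\begin{align}
\rho_\alpha(M)=\rho^{\mathrm{c}}_\alpha(M).
\end{align}
\end{thm}

The numbers (\ref{eN}) are rational, while $\rho_\alpha$ takes irrational values already on the circle. So the limit cannot be removed. The estimate (\ref{eerr}) makes it effective, and it also solves the problem of Lim and Weinberger.

\begin{thm}\label{tC}
Suppose that $M$ has a PL triangulation with $t$ simplices of dimension $2l-1$. Then for every unitary flat bundle $\alpha$,
\begin{align}
|\rho^{\mathrm{c}}_\alpha(M)|\le 2^l\binom{2l}{l}(2l)!\cdot t\cdot\rk\alpha .
\end{align}
If $\dim M=3$, then $|\rho_\alpha(M)|\le120\,t\cdot\rk\alpha$.
\end{thm}

No bound on the local complexity of the triangulation is assumed.

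The method has three further applications. Theorem \ref{tE} extends the formula to equivariant eta invariants of isometries of finite order. Theorem \ref{tL2} shows that the Cheeger--Gromov invariant of $M$ is exactly an $L^2$-signature of $W$. This recovers the bounds of \cite{Cha,LW}, with $120$ in place of Cha's constant $363090$, and gives a combinatorial formula for the eta invariant of a locally symmetric space. Theorem \ref{tF} expresses the relative eta form of a flat bundle through signatures and the fiberwise cohomology.

The idea of the proof is simple. The sequence $n^{-k}\rho_{\alpha^{\otimes k}}(M)$ is bounded and starts at $0$. Such a sequence is determined by its differences of order $m$, and $W$ exhibits these differences as signatures.

The ingredients have well known antecedents. The construction of $W$ is a case of the reflection construction of Davis \cite{Da}. It realizes by a bordism the fact that a product of virtual bundles vanishes if each factor is trivial on one member of a cover. Nilpotence of this kind also drives the localization theorem in \cite{LM1}. Recovering a secondary invariant from a signature cocycle by averaging is familiar in dimension one, from the work of Barge--Ghys \cite{BG} and Cappell--Lee--Miller \cite{CLM} on the Maslov index.

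The plan of the paper is the following.

In Section \ref{s1}, we construct $\rho^{\mathrm{c}}$ and prove Theorems \ref{tA} and \ref{tC}. In Section \ref{s2}, we state the equivariant theorem. In Section \ref{s3}, we deduce it and Theorem \ref{tB} from two intermediate results, which are proved in Section \ref{s4}. Section \ref{s5} treats Cheeger--Gromov invariants and eta forms.

Throughout, manifolds are compact and oriented unless they are covering spaces or bases of fibrations. Flat bundles are unitary and of constant positive rank. A \emph{multiple} of a flat bundle $\beta$ is a bundle $\beta\otimes\C^r$. We write $\N=\{0,1,2,\dots\}$ and $[m]=\{1,\dots,m\}$. For $\bk\in\N^m$ and $S\subset[m]$, we put $k_S=\sum_{i\in S}k_i$ and $|\bk|=k_{[m]}$.

\section{The combinatorial rho invariant}\label{s1}

This section takes place in the PL category. In Section \ref{s11}, we list the properties of signatures that we use. In Section \ref{s12}, we construct the reflection manifold. In Section \ref{s13}, we prove an averaging lemma. Sections \ref{s14} and \ref{s15} contain the proofs of Theorems \ref{tA} and \ref{tC}.

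\subsection{Twisted signatures}\label{s11}

Let $Y$ be a $2l$-manifold, possibly with boundary, and let $\beta$ be a flat bundle on $Y$. The cup product and the metric of $\beta$ define a form on $H^l(Y,\partial Y;\beta)$. It is Hermitian for even $l$, and becomes Hermitian after multiplication by $\pm\sqrt{-1}$ for odd $l$. Its signature is $\sign(Y;\beta)$, with the sign convention of \cite{APS2}. We write $\sign(Y)=\sign(Y;\C)$.

Let $c(Y)$ be the least number of $l$-cells of a finite CW complex homotopy equivalent to $Y$. We use the following standard consequences of Poincar\'e--Lefschetz duality.

\begin{itemize}
\item[(S1)] The signature is additive in $\beta$ and changes sign with the orientation. It is additive under disjoint union, and it is unchanged when entire boundary components are glued in pairs (Novikov additivity).
\item[(S2)] If $(Y,\beta)$ is the boundary of a manifold with a flat bundle, then $\sign(Y;\beta)=0$.
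\item[(S3)] $|\sign(Y;\beta)|\le\dim H_l(Y;\beta)\le c(Y)\rk\beta$.
\end{itemize}

Set
\begin{align}
\df(Y;\beta)=\sign(Y)-\frac{\sign(Y;\beta)}{\rk\beta}.
\end{align}
This number does not change if $\beta$ is replaced by a multiple.

\subsection{The reflection manifold}\label{s12}

In this subsection, $M$ is a closed manifold whose dimension $d$ may have either parity, and $\alpha$ is a flat bundle of rank $n$ on $M$. Let $\R_+=[0,\infty)$.

\begin{defn}
A \emph{colouring} of $M$ is a cover by compact subpolyhedra $D_1,\dots,D_m$ with the following property. For $x\in M$, put $J=J(x)=\{i: x\in D_i\}$. Then there is a PL chart at $x$, with values in $\R^{d+1-|J|}\times\partial(\R_+^J)$, which sends $x$ to $0$ and in which $D_i=\{y_i=0\}$ for $i\in J$. Here $(y_i)_{i\in J}$ are the coordinates of $\R_+^J$.

The colouring is \emph{adapted} to $\alpha$ if $\alpha$ has a flat unitary trivialization over each $D_i$. We then fix such trivializations.
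\end{defn}

Let $K$ be a PL triangulation of $M$ and $K'$ its barycentric subdivision. Give the colour $i$ to the barycentres of the $(i-1)$-simplices of $K$. The vertices of a simplex of $K'$ have distinct colours. Let $\phi_i$ be the function which is affine on each simplex of $K'$, equals $1$ at the vertices of colour $i$, and vanishes at the other vertices. Set
\begin{align}\label{eD}
D_i=\{x\in M:\ \phi_i(x)=\max_j\phi_j(x)\},\qquad 1\le i\le d+1.
\end{align}
These are the sets used in the introduction.

\begin{lemma}\label{lcol}
The sets (\ref{eD}) form a colouring which is adapted to every flat bundle.
\end{lemma}
\begin{proof}
The set $D_i$ is the disjoint union of the cells dual to the vertices of $K'$ of colour $i$. These cells are balls, so every flat bundle is trivial over $D_i$.

Let $x$ lie in the interior of the simplex $\sigma$ of $K'$. A point near $x$ is determined by two independent sets of data: the differences of its barycentric coordinates at the vertices of $\sigma$, and its remaining barycentric coordinates. The latter range over a neighbourhood of the apex in the cone on the link of $\sigma$, which is a PL ball. All colours in $J=J(x)$ occur in $\sigma$. Therefore the map $(\phi_i)_{i\in J}$, with values in $\R^J/\R(1,\dots,1)$, can be completed to a PL chart at $x$. The formulas $y_i=\max_{j\in J}\phi_j-\phi_i$ identify $\R^J/\R(1,\dots,1)$ with $\partial(\R_+^J)$ and give the required chart.
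\end{proof}

Given a colouring, define
\begin{align}\label{eW}
W=\big\{(S,x,s):\ S\subset[m],\ x\in M,\ s\in[0,1]\big\}\big/\sim,
\end{align}
where $(S,x,1)\sim(S',x,1)$ if the symmetric difference of $S$ and $S'$ is contained in $J(x)$. We call the image of $\{S\}\times M\times[0,1]$ the \emph{chamber} $S$, and we write $M_S=\{S\}\times M\times\{0\}$.

Assume that the colouring is adapted to $\alpha$. Let $W_i'$ be the union of the chambers with $i\in S$, and let $W_i''$ be the union of the other chambers. The projection $W\to M$ maps $W_i'\cap W_i''$ into $D_i$. So the trivialization over $D_i$ glues the pull-back of $\alpha$ on $W_i'$ to the trivial bundle $\C^n$ on $W_i''$. Let $\alpha_i$ be the resulting flat bundle on $W$. For $\bk\in\N^m$, set
\begin{align}\label{eak}
\alpha(\bk)=\alpha_1^{\otimes k_1}\otimes\cdots\otimes\alpha_m^{\otimes k_m}.
\end{align}

\begin{prop}\label{pW}
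The space $W$ is a compact oriented PL manifold of dimension $d+1$, and it has an orientation reversing involution. We have
\begin{align}\label{ebd}
\partial W=\bigsqcup_{S\subset[m]}(-1)^{|S|}M_S,
\end{align}
and the restriction of $\alpha(\bk)$ to $M_S$ is a multiple of $\alpha^{\otimes k_S}$.
\end{prop}
\begin{proof}
Take a chart $(w,y)$ at $x$ as in the definition of a colouring. The map
\[
(w,y,s)\mapsto\big(w,\ y+(1-s)(1,\dots,1)\big)
\]
identifies a neighbourhood of $(x,1)$ in $M\times[0,1]$ with a neighbourhood of $0$ in $\R^{d+1-|J|}\times\R_+^J$. It takes $D_i\times\{1\}$ to the facet $\{y_i=0\}$. The $2^{|J|}$ chambers which meet at the class of $(S,x,1)$ thus fit together as the orthants of $\R^J$ do. Hence $W$ is a PL manifold whose boundary is the union of the $M_S$.

Orient $M\times[0,1]$ so that the boundary component $M\times\{0\}$ is $M$. Give the chamber $S$ this orientation multiplied by $(-1)^{|S|}$. Two chambers with a common facet induce opposite orientations on it. So $W$ is oriented and (\ref{ebd}) holds. Adding $1$ to $S$, or removing it, defines an orientation reversing involution. Finally, $\alpha_i$ restricts on $M_S$ to $\alpha$ if $i\in S$, and to $\C^n$ otherwise.
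\end{proof}

\subsection{An averaging lemma}\label{s13}

Give $\R[z]$ the norm $\|\sum a_kz^k\|=\sum|a_k|$, which is submultiplicative. Let $I$ be the ideal of the polynomials vanishing at $z=1$. If $P=\sum a_kz^k\in I$, then
\begin{align}\label{eP}
P=-\sum a_k(1-z^k).
\end{align}
Thus a linear form on $I$ is bounded if and only if its values on the elements $1-z^k$ are bounded. Also, $I^m$ is spanned by the products
\begin{align}\label{ePi}
\Pi_\bk=\prod_{i=1}^m(1-z^{k_i})=\sum_{S\subset[m]}(-1)^{|S|}(z^{k_S}-1),\qquad \bk\in\N^m .
\end{align}
For $N\ge1$, set
\begin{align}
u_N=\frac1N\sum_{k=0}^{N-1}(1-z^k)\in I.
\end{align}

\begin{lemma}\label{lav}
For $m\ge1$, we have
\begin{align}\label{eav}
(1-z)u_N^{m-1}=\frac1{N^{m-1}}\sum_{0\le k_2,\dots,k_m<N}\Pi_{(1,k_2,\dots,k_m)},
\qquad
\big\|(1-z)(1-u_N^{m-1})\big\|\le\frac{2^m}N .
\end{align}
Consequently $Pu_N^{m-1}\to P$ for every $P\in I$, and $I^m$ is dense in $I$.
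\end{lemma}
\begin{proof}
The first formula follows by expanding the product. We have $(1-z)(1-u_N)=(1-z^N)/N$ and $\|u_N\|\le2$. Multiplying the first of these by $1+u_N+\cdots+u_N^{m-2}$ gives the estimate. The last assertion follows because $1-z$ generates $I$.
\end{proof}

For smooth manifolds, the next result is a well known consequence of the index theorem. The reflection manifold gives a direct proof.

\begin{prop}\label{pclosed}
If $Y$ is a closed $2l$-manifold, then $\df(Y;\beta)=0$ for every flat bundle $\beta$.
\end{prop}
\begin{proof}
Define a linear form on $I$ by $z^k-1\mapsto\df(Y;\beta^{\otimes k})$. It is bounded by (S3). Apply Lemma \ref{lcol} and Proposition \ref{pW} to $(Y,\beta)$. Then (S2) gives
\[
\sum_{S\subset[m]}(-1)^{|S|}\frac{\sign(Y;\beta^{\otimes k_S})}{(\rk\beta)^{k_S}}=0\qquad\text{for all }\bk\in\N^m.
\]
By (\ref{ePi}), the linear form vanishes on $I^m$. By Lemma \ref{lav}, it vanishes on $I$, and in particular on $z-1$.
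\end{proof}

\subsection{Proof of Theorem \ref{tA}}\label{s14}

Fix a closed manifold $M$ of dimension $2l-1$ and a flat bundle $\alpha$ of rank $n$ on $M$.

\begin{defn}
A \emph{filling} is a $2l$-manifold $Y$ with a flat bundle $\beta$, together with the following data: an identification of $\partial Y$ with a finite disjoint union of copies $\var_jM$, where $\var_j=\pm1$, and integers $k_j\in\N$ such that $\beta$ is isomorphic to a multiple of $\alpha^{\otimes k_j}$ on the $j$-th copy. Its \emph{boundary polynomial} is
\begin{align}
\partial(Y,\beta)=\sum_j\var_j(z^{k_j}-1)\in I.
\end{align}
\end{defn}

For example, take any colouring adapted to $\alpha$. By Proposition \ref{pW}, $(W,\alpha(\bk))$ is a filling and $\sign(W)=0$. So
\begin{align}\label{eWfill}
\partial(W,\alpha(\bk))=\Pi_\bk,\qquad
\df(W;\alpha(\bk))=-n^{-|\bk|}\sign(W;\alpha(\bk)).
\end{align}

\begin{thm}\label{tell}
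There is a unique bounded linear form $\ell:I\to\R$ such that
\begin{align}\label{eell}
\ell\big(\partial(Y,\beta)\big)=\df(Y;\beta)
\end{align}
for every filling. For every adapted colouring, $|\ell(P)|\le c(W)\|P\|$.
\end{thm}
\begin{proof}
Fix an adapted colouring with $m$ colours. By (\ref{eWfill}), the condition (\ref{eell}) prescribes $\ell$ on the dense subspace $I^m$. This proves uniqueness. We prove existence and the bound in three steps.

a) Let $\mathcal{V}\subset I$ be the span of all boundary polynomials. We claim that (\ref{eell}) defines a linear form $\ell_0$ on $\mathcal{V}$. So we must show that $\sum_a c_a\,\partial(Y_a,\beta_a)=0$ implies $\sum_a c_a\df(Y_a;\beta_a)=0$.

Boundary polynomials have integer coefficients, so it is enough to treat integers $c_a$. Repeating fillings and reversing orientations, we may assume that all $c_a$ equal $1$. Passing to multiples, we may assume that all $\beta_a$ have the same rank $R$.

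Let $(Y,\beta)$ be the disjoint union of the fillings $(Y_a,\beta_a)$ and of the fillings $(-Y_a,\C^R)$, the latter with all exponents equal to $0$. Then $\df(Y;\beta)=\sum_a\df(Y_a;\beta_a)$, and the boundary copies of $Y$ satisfy $\sum_j\var_jz^{k_j}=0$. Hence these copies can be grouped in pairs with opposite signs and the same exponent $k$. On both members of a pair, $\beta$ is isomorphic to $\alpha^{\otimes k}\otimes\C^{R/n^k}$. Gluing the pairs gives a closed manifold with a flat bundle. By (S1) and Proposition \ref{pclosed}, $\df(Y;\beta)=0$. This proves the claim.

b) We have $I^m\subset\mathcal{V}$. Put $c=c(W)$ and $v_N=u_N^{m-1}$. By (\ref{eWfill}) and (S3), $|\ell_0(\Pi_\bk)|\le c$ for all $\bk$. Now use (\ref{eP}) and the fact that $u_N$ is a convex combination of elements $1-z^k$. For $P,P_1,\dots,P_m\in I$, we get
\begin{align}\label{emult}
|\ell_0(P_1\cdots P_m)|\le c\,\|P_1\|\cdots\|P_m\|,\qquad |\ell_0(Pv_N)|\le c\,\|P\|.
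\end{align}
For $N,N'\ge1$,
\[
\ell_0(Pv_N)-\ell_0(Pv_{N'})=\ell_0\big((P-Pv_{N'})v_N\big)-\ell_0\big((P-Pv_N)v_{N'}\big).
\]
By (\ref{emult}) and Lemma \ref{lav}, the right hand side tends to $0$ as $N,N'\to\infty$. So
\[
\ell(P)=\lim_{N\to\infty}\ell_0(Pv_N)
\]
exists, and $|\ell(P)|\le c\|P\|$. Apply the first inequality in (\ref{emult}) with $P_1$ replaced by $P_1-P_1v_N$. It shows that $\ell=\ell_0$ on $I^m$.

c) It remains to check (\ref{eell}) for an arbitrary filling $(Y,\beta)$. Define $T:I\to I$ by
\[
(TP)(z)=\sum_j\var_jP(z^{k_j}).
\]
The map $T$ is bounded and $T(I^m)\subset I^m$. For $q\in\N$, the pair $(Y,\beta^{\otimes q})$ is a filling with boundary polynomial $T(z^q-1)$. Hence $T(I)\subset\mathcal{V}$, and (S3) gives $|\ell_0(T(z^q-1))|\le2c(Y)$ for all $q$.

So $\ell_0\circ T$ and $\ell\circ T$ are bounded linear forms on $I$. By b) they agree on $I^m$, and hence on $I$. Evaluating them at $z-1$ gives (\ref{eell}).
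\end{proof}

We can now prove Theorem \ref{tA}. Use the colouring (\ref{eD}). By (\ref{eN}), (\ref{eav}), (\ref{eWfill}) and (\ref{eell}),
\[
\rho^N_\alpha(K)=n\,\ell\big((z-1)u_N^{m-1}\big).
\]
By Lemma \ref{lav} and Theorem \ref{tell}, the limit exists and
\begin{align}\label{erc}
\rho^{\mathrm{c}}_\alpha(M)=n\,\ell(z-1).
\end{align}
The characterization of $\ell$ involves neither $K$ nor the trivializations. So $\rho^{\mathrm{c}}_\alpha(M)$ depends only on $M$ and $\alpha$. If $(M,\alpha)$ is the boundary of $(Y,\alpha)$, then $(Y,\alpha)$ is a filling with boundary polynomial $z-1$, and (\ref{eell}) becomes (\ref{eAPS}).

By (S3), $|\rho_\alpha^N(K)|\le n\,c(W)$. By (\ref{eav}), $|\rho^{\mathrm{c}}_\alpha(M)-\rho^N_\alpha(K)|\le2^mn\,c(W)/N$. So (\ref{eerr}) follows from the next lemma, which finishes the proof of Theorem \ref{tA}.

\begin{lemma}\label{lcells}
For the colouring (\ref{eD}), $c(W)\le b(K)$.
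\end{lemma}
\begin{proof}
Increasing $s$ to $1$ is a deformation retraction of $W$ onto the image $W^1$ of $\{s=1\}$. Consider the cell decomposition of $M$ dual to $K'$. The cell dual to a $j$-simplex has dimension $d-j$. On its interior, $J(x)$ is constant and has $j+1$ elements. By (\ref{eW}), this open cell has exactly $2^{m-j-1}=2^{d-j}$ copies in $W^1$. These copies are the cells of a CW structure on $W^1$. The cells of dimension $l$ correspond to $j=l-1$, so there are $b(K)$ of them.
\end{proof}

\subsection{Proof of Theorem \ref{tC}}\label{s15}

The complex $K'$ has $(2l)!\,t$ top dimensional simplices. Each of them has $\binom{2l}{l}$ faces of dimension $l-1$. So $b(K)\le2^l\binom{2l}l(2l)!\,t$, and the first assertion follows from (\ref{eerr}).

Let $d=3$, and let $v$ be the number of vertices of $K$. Since $\chi(M)=0$, the complex $K$ has $2t$ triangles and $v+t$ edges. Hence $K'$ has $2v+4t$ vertices and $24t$ tetrahedra, and therefore $2v+28t$ edges. Every vertex of $K$ lies in at least four tetrahedra, so $v\le t$. Thus
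\[
b(K)=4(2v+28t)\le120\,t.
\]
Since $3$-manifolds are smoothable, the second assertion follows from (\ref{eerr}) and Theorem \ref{tB}. The proof of the latter, given below, does not use Theorem \ref{tC}. \qed

\begin{rem}
Oriented smooth and PL bordism agree rationally. So a multiple of any PL pair $(M,\alpha)$ is bordant to a smooth pair. There is therefore at most one additive extension of $\rho$ to PL manifolds which satisfies (\ref{eAPS}). The invariant $\rho^{\mathrm{c}}$ is additive by (\ref{eN}), and by Theorems \ref{tA} and \ref{tB} it is this extension. Thus Theorem \ref{tC} concerns the usual Atiyah--Patodi--Singer invariants of PL manifolds.
\end{rem}

\section{Equivariant eta invariants as signatures}\label{s2}

From now on manifolds are smooth, unless we say otherwise. In Section \ref{s21}, we recall the equivariant signature theorem. In Section \ref{s22}, we construct a smooth equivariant reflection manifold and state the equivariant formula.

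\subsection{The equivariant signature theorem}\label{s21}

Let $M$ be a closed Riemannian manifold of dimension $2l-1$. Let $G$ be a finite cyclic group, with generator $g$, which acts on $M$ by orientation preserving isometries. For a $G$-equivariant flat bundle $\beta$, let $D_\beta$ be the odd signature operator with coefficients in $\beta$, normalized as in \cite{APS2}. The equivariant eta invariant $\eta_g(M;\beta)$ is the value at $s=0$ of
\[
\sum_{\lambda\ne0}\mathrm{sgn}(\lambda)\,|\lambda|^{-s}\,\tr\big(g|\ker(D_\beta-\lambda)\big).
\]
Set
\begin{align}
\rho_{g,\beta}(M)=\eta_g(M;\beta)-\rk\beta\cdot\eta_g(M;\C).
\end{align}

Let $Y$ be a Riemannian $2l$-manifold whose metric is a product near the boundary. Suppose that $G$ acts on $Y$ by orientation preserving isometries, and let $E$ be an equivariant flat bundle on $Y$. Let $\sign_g(Y;E)$ be the trace of $g$ on the positive part of the intersection form minus its trace on the negative part. The signature theorem of Atiyah--Patodi--Singer \cite[\S2]{APS2}, in the equivariant form due to Donnelly \cite{Do}, reads
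\begin{align}\label{eDon}
\sign_g(Y;E)=\int_{Y^g}\mathcal{L}_g\cdot\tr(g|E)-\eta_g(\partial Y;E).
\end{align}
Here $\mathcal{L}_g$ is a density on the fixed point set. It is locally determined by $g$, the metric and the orientation of $Y$, and it changes sign with the orientation.

\subsection{The smooth reflection manifold}\label{s22}

Let $\alpha$ be an equivariant flat bundle of rank $n$ on $M$.

\begin{assump}\label{ass}
The element $g$ acts as the identity on the fibers of the bundle over $M^g$.
\end{assump}

This is no restriction if $G$ is trivial or if $M^g$ is empty. It passes to tensor powers. We assume that it holds for $\alpha$.

Cover $M$ by invariant open sets $U_1,\dots,U_m$ of the following two kinds.

For $i\le p$, the set $U_i$ is a small geodesic ball centred on $M^g$. By Assumption \ref{ass}, parallel transport from the centre gives an invariant flat unitary trivialization of $\alpha$ over $U_i$.

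For $j>p$, the set $U_j$ is a disjoint union of small balls of equal radius, centred at the points of an orbit $Gx_j$ with $x_j\notin M^g$. Choose a character $\chi_j$ of $G$ which is trivial on the stabilizer of $x_j$ and has $\chi_j(g)\ne1$. We regard $\chi_j$ as an equivariant flat line bundle on $M$. It has an invariant flat unit section over $U_j$, equal to $\chi_j(h)$ on the ball centred at $hx_j$. Set
\begin{align}
\kappa=\prod_{j>p}\big(1-\chi_j(g)\big)\ne0 .
\end{align}

Choose smooth invariant functions $\phi_i\ge0$, supported in $U_i$ and without a common zero. Define
\begin{align}
\Phi:M\times\R_+\times\R^m\to\R^m,\qquad \Phi(x,s,y)=\big(y_i^2+s\phi_i(x)\big)_{1\le i\le m}.
\end{align}
By Sard's theorem, $\Phi$ has a regular value $a\in(0,\infty)^m$. It is also a regular value of the restriction of $\Phi$ to $\{s=0\}$. So
\begin{align}
V=\Phi^{-1}(a)
\end{align}
is a smooth orientable $2l$-manifold with boundary $V\cap\{s=0\}$. It is compact, because $\max_i\phi_i$ has a positive lower bound.

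The group $G$ acts on $V$ through the first factor and preserves the orientation. The reflections $y_i\mapsto-y_i$ commute with $G$. They preserve $\Phi$ and reverse the orientation of the ambient space, so they reverse the orientation of $V$. For $S\subset[m]$, let $M_S\subset\partial V$ be the copy of $M$ on which $y_i<0$ exactly for $i\in S$. We orient $V$ so that
\begin{align}\label{ebdV}
\partial V=\bigsqcup_{S\subset[m]}(-1)^{|S|}M_S .
\end{align}

The projection $q:V\to M$ maps $V\cap\{y_i=0\}$ into $U_i$. For $i\le p$, glue $q^*\alpha$ on $\{y_i\le0\}$ to $\C^n$ on $\{y_i\ge0\}$, and call the result $\alpha_i$. For $j>p$, glue $q^*\chi_j$ on $\{y_j\le0\}$ to $\C$ on $\{y_j\ge0\}$, and call the result $L_j$. These are equivariant flat bundles on $V$. Put $L=\bigotimes_{j>p}L_j$, and define $\alpha(\bk)$ for $\bk\in\N^p$ as in (\ref{eak}).

\begin{thm}\label{tE}
i) If $M^g\neq\emptyset$ and $\alpha$ satisfies Assumption \ref{ass}, then
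\begin{align}
\rho_{g,\alpha}(M)=\frac1\kappa\lim_{N\to\infty}\frac1{N^{p-1}}\sum_{0\le k_2,\dots,k_p<N}
\frac{\sign_g\big(V;\alpha(1,k_2,\dots,k_p)\otimes L\big)}{n^{k_2+\cdots+k_p}} .
\end{align}

ii) If $M^g=\emptyset$, then
\begin{align}\label{efree}
\eta_g(M;\alpha)=-\frac1\kappa\sign_g(V;q^*\alpha\otimes L).
\end{align}
\end{thm}

\section{Proof of Theorems \ref{tB} and \ref{tE}}\label{s3}

We keep the notation of Section \ref{s2}. In Section \ref{s31}, we state two intermediate results. In Section \ref{s32}, we deduce the theorems from them.

\subsection{Intermediate results}\label{s31}

The following two statements will be proved in Section \ref{s4}.

\begin{thm}\label{tbound}
There is a constant $C$, depending only on the Riemannian $G$-manifold $M$, such that $|\rho_{g,\beta}(M)|\le C\rk\beta$ for every equivariant flat bundle $\beta$ satisfying Assumption \ref{ass}.
\end{thm}

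Define a linear form $\ell_g:I\to\C$ by
\begin{align}\label{elg}
\ell_g(z^k-1)=n^{-k}\rho_{g,\alpha^{\otimes k}}(M).
\end{align}
By Theorem \ref{tbound}, $\ell_g$ is bounded.

\begin{thm}\label{tid}
If $p=0$, then (\ref{efree}) holds. If $p\ge1$, then for all $\bk\in\N^p$,
\begin{align}\label{eid}
n^{-|\bk|}\sign_g\big(V;\alpha(\bk)\otimes L\big)=-\kappa\,\ell_g(\Pi_\bk).
\end{align}
\end{thm}

\subsection{Proof of the two theorems}\label{s32}

We have $p=0$ exactly when $M^g=\emptyset$. So Theorem \ref{tE} ii) is contained in Theorem \ref{tid}. Let $p\ge1$. By (\ref{eav}) and (\ref{eid}), the $N$-th mean in Theorem \ref{tE} i) equals
\[
\kappa\,n\,\ell_g\big((z-1)u_N^{p-1}\big).
\]
Since $\ell_g$ is bounded, Lemma \ref{lav} shows that this converges to $\kappa\,n\,\ell_g(z-1)=\kappa\,\rho_{g,\alpha}(M)$. This proves Theorem \ref{tE}.

Now let $G$ be trivial. Then $p=m$, $\kappa=1$ and $L=\C$. Give $M$ and $V$ the PL structures defined by smooth triangulations. By (\ref{ebdV}), $(V,\alpha(\bk))$ is a filling with boundary polynomial $\Pi_\bk$. Also $\sign(V)=0$, since $V$ has an orientation reversing involution. Let $\ell$ be the linear form of Theorem \ref{tell}. By (\ref{eell}) and (\ref{eid}),
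\[
\ell(\Pi_\bk)=-n^{-|\bk|}\sign(V;\alpha(\bk))=\ell_1(\Pi_\bk)\qquad\text{for all }\bk\in\N^m .
\]
So the bounded linear forms $\ell$ and $\ell_1$ agree on $I^m$. By Lemma \ref{lav}, they agree on $I$. From (\ref{erc}) and (\ref{elg}) we conclude that
\[
\rho^{\mathrm{c}}_\alpha(M)=n\,\ell(z-1)=n\,\ell_1(z-1)=\rho_\alpha(M).
\]
This proves Theorem \ref{tB}. \qed

\section{Proof of the intermediate results}\label{s4}

\subsection{Proof of Theorem \ref{tbound}}

The argument is of the type used by Cheeger--Gromov \cite{CG} and Ramachandran \cite{Ra}. We need no information on the size of $C$.

Components of $M$ which are not preserved by $g$ contribute nothing, so we may assume that $M$ is connected. Let $\widetilde M$ be its universal covering, $F\subset\widetilde M$ a compact fundamental domain, and $\widetilde D$ the odd signature operator of $\widetilde M$. For $0<t\le1$, the kernels of $e^{-t\widetilde D^2}$ and $\widetilde De^{-t\widetilde D^2}$ at $(x,x')$ are bounded by
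\begin{align}\label{eGauss}
C_1t^{-l}\exp\big(-C_2\,\mathrm{dist}(x,x')^2/t\big),
\end{align}
by finite propagation speed \cite{CGT}. The number of points of an orbit of $\pi_1(M)$ in a ball of $\widetilde M$ grows at most exponentially with the radius.

Let $\Lambda$ be the set of lifts of $g$ to $\widetilde M$. Each $\gamma\in\Lambda$ acts by a unitary map $\beta(\gamma)$ on the space of parallel sections of the pull-back of $\beta$. The method of images gives
\begin{align}\label{eim}
\Tr\big[gD_\beta e^{-tD_\beta^2}\big]=\sum_{\gamma\in\Lambda}\tr\beta(\gamma)\int_F\tr\big[\gamma\,(\widetilde De^{-t\widetilde D^2})(\gamma^{-1}x,x)\big]\,dx .
\end{align}
Set
\[
\theta(t)=\Tr\big[gD_\beta e^{-tD_\beta^2}\big]-\rk\beta\cdot\Tr\big[gD_\C e^{-tD_\C^2}\big].
\]
Then $\theta(t)$ is the sum (\ref{eim}) with $\tr\beta(\gamma)$ replaced by $\tr\beta(\gamma)-\rk\beta$. This coefficient has absolute value at most $2\rk\beta$. By Assumption \ref{ass}, it vanishes if $\gamma$ has a fixed point.

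Only finitely many $\gamma\in\Lambda$ move some point of $F$ by less than $1$. Hence there is $\delta>0$ such that every $\gamma\in\Lambda$ without fixed points moves all points of $F$ by at least $\delta$. By (\ref{eGauss}),
\begin{align}\label{esmall}
|\theta(t)|\le C_3\rk\beta\cdot e^{-C_4/t}\qquad\text{for }0<t\le1,
\end{align}
where $C_3,C_4>0$ do not depend on $\beta$. Taking Mellin transforms, we get
\begin{align}\label{eMellin}
\rho_{g,\beta}(M)=\frac1{\sqrt\pi}\int_0^\infty\theta(t)\,\frac{dt}{\sqrt t}.
\end{align}

For $\lambda\in\R$, we have
\[
\frac1{\sqrt\pi}\int_1^\infty|\lambda|e^{-t\lambda^2}\frac{dt}{\sqrt t}\le e^{-\lambda^2}.
\]
So the part $t\ge1$ of (\ref{eMellin}) is bounded by $\Tr[e^{-D_\beta^2}]+\rk\beta\cdot\Tr[e^{-D_\C^2}]$. The method of images and (\ref{eGauss}) at $t=1$ bound this by $C_5\rk\beta$, with $C_5$ independent of $\beta$. Together with (\ref{esmall}), this proves Theorem \ref{tbound}. \qed

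\subsection{Proof of Theorem \ref{tid}}

The coordinates $(x,s)$ give a collar of $\partial V$ which is invariant under $G$ and under the reflections. Choose a metric on $V$ which is invariant under all these maps and which is the product metric on a smaller collar.

Let $p=0$. Then $V^g$ is empty. On $M_S$, the bundle $q^*\alpha\otimes L$ is $\alpha\otimes\bigotimes_{j\in S}\chi_j$. Twisting by a character $\chi$ multiplies $\eta_g$ by $\chi(g)$. So (\ref{eDon}) and (\ref{ebdV}) give
\[
\sign_g(V;q^*\alpha\otimes L)=-\sum_{S\subset[m]}(-1)^{|S|}\prod_{j\in S}\chi_j(g)\cdot\eta_g(M;\alpha)=-\kappa\,\eta_g(M;\alpha).
\]

Let $p\ge1$ and $E=\alpha(\bk)\otimes L$. The set $V^g$ lies over $M^g$, which is disjoint from $U_j$ for $j>p$. So $y_j\neq0$ on $V^g$ for these $j$. By Assumption \ref{ass}, on $V^g$ we have
\[
\tr(g|E)=n^{|\bk|}\prod_{j>p,\ y_j<0}\chi_j(g).
\]
This function is invariant under $y_1\mapsto-y_1$. That reflection is an orientation reversing isometry which commutes with $g$, so it changes the sign of $\mathcal{L}_g$. Hence the integral in (\ref{eDon}) vanishes.

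In the boundary term, the sum over the possible sets $S\cap\{p+1,\dots,m\}$ produces the factor $\kappa$, as in the first case. We obtain
\[
n^{-|\bk|}\sign_g(V;E)=-\kappa\sum_{S\subset[p]}(-1)^{|S|}\,n^{-k_S}\,\eta_g(M;\alpha^{\otimes k_S}).
\]
Since $\sum_{S\subset[p]}(-1)^{|S|}=0$, we may replace $\eta_g(M;\alpha^{\otimes k_S})$ by $\rho_{g,\alpha^{\otimes k_S}}(M)$ on the right. By (\ref{ePi}) and (\ref{elg}), this is (\ref{eid}). \qed

\section{Cheeger--Gromov invariants and eta forms}\label{s5}

In Section \ref{s51}, we treat the regular representation, for which no averaging is needed. In Section \ref{s52}, we combine Theorem \ref{tB} with the adiabatic limit formula.

\subsection{Cheeger--Gromov invariants}\label{s51}

Let $M$ be a closed manifold of dimension $d=2l-1$, with $l$ even. Let $P\to M$ be a principal bundle for a countable discrete group $\Gamma$. The Cheeger--Gromov invariant is $\rho^{(2)}(M;P)=\eta^{(2)}(M;P)-\eta(M;\C)$, where $\eta^{(2)}$ is defined on $P$ with the von Neumann trace.

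This invariant vanishes if $P$ is trivial, and it is unchanged by induction along an injective homomorphism of groups. It is additive, and if $(M,P)$ bounds $(Y,P)$, then
\begin{align}\label{eL2}
\rho^{(2)}(M;P)=\sign(Y)-\sign^{(2)}(Y;P).
\end{align}
See \cite{CG,Ra,LS}. It extends to PL manifolds with the same properties \cite{CW}, \cite[\S2]{Cha}.

Let $K$ be a PL triangulation of $M$, and let $W$ be the reflection manifold of the colouring (\ref{eD}). The bundle $P$ is trivial over each $D_i$. So the construction of $\alpha_i$ in Section \ref{s12} gives principal $\Gamma$-bundles $P_1,\dots,P_m$ on $W$. Let $Q$ be their fiber product. It is a principal $\Gamma^m$-bundle.

\begin{thm}\label{tL2}
We have
\begin{align}\label{eL2W}
\rho^{(2)}(M;P)=\sign^{(2)}(W;Q),\qquad |\rho^{(2)}(M;P)|\le b(K).
\end{align}
If $M$ is a connected locally symmetric space and $P$ is its universal covering, then
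\begin{align}
\eta(M;\C)=-\sign^{(2)}(W;Q).
\end{align}
\end{thm}
\begin{proof}
Over $M_S$, the bundle $Q$ is induced from $P$ by the homomorphism $\Gamma\to\Gamma^m$ whose $i$-th component is the identity for $i\in S$ and is trivial otherwise. This homomorphism is injective if $S\ne\emptyset$, and $Q$ is trivial over $M_\emptyset$. Since $\sum_{S\ne\emptyset}(-1)^{|S|}=-1$, we get $\rho^{(2)}(\partial W;Q)=-\rho^{(2)}(M;P)$. The equality in (\ref{eL2W}) now follows from (\ref{eL2}) and $\sign(W)=0$.

The $L^2$-signature is bounded by the $l$-th $L^2$-Betti number, and hence by $c(W)$. So the inequality follows from Lemma \ref{lcells}.

Finally, $\eta^{(2)}$ is the integral over a fundamental domain of a function on $P$ which changes sign under orientation reversing isometries. If $P$ is a symmetric space of odd dimension, every point is fixed by such an isometry, namely the geodesic symmetry. So $\eta^{(2)}=0$.
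\end{proof}

\subsection{Eta forms}\label{s52}

Let $\pi:X\to B$ be a smooth fibration with closed oriented fiber $Z$, equipped with a vertical metric and a horizontal subbundle. For a flat bundle $\beta$ on $X$, the kernel of the fiberwise signature operator is the flat bundle $H(Z;\beta)$ on $B$. So the Bismut--Cheeger eta form $\tilde\eta(\beta)\in\Omega^*(B)$ is defined.

Suppose that $B$ is closed, oriented and Riemannian, and that $\dim X$ is odd. Let $X_\var$ denote $X$ with the metric in which the base is enlarged by the factor $1/\var$. We use the adiabatic limit formula of Dai \cite[Theorem 0.3]{Dai}; for flat coefficients, see \cite{BM} and \cite[\S3.3.2]{Bo}. With the homogeneous components of $\tilde\eta$ normalized accordingly, it reads
\begin{align}\label{eDai}
\lim_{\var\to0}\eta(X_\var;\beta)=\int_BL(TB)\wedge\tilde\eta(\beta)+\eta\big(B;H(Z;\beta)\big)+\tau(X;\beta).
\end{align}
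Here $L(TB)$ is the Hirzebruch form. The second term is the eta invariant of the signature operator of $B$ with coefficients in $H(Z;\beta)$, formed with the $L^2$ metric and the fiberwise Hodge star. The integer $\tau(X;\beta)$ is the sum of the signatures of the forms defined by the differentials $d_r$, $r\ge2$, of the Leray spectral sequence.

Now let $B$ be arbitrary. For a flat bundle $\alpha$ of rank $n$ on $X$, set $\tilde\rho_\alpha=\tilde\eta(\alpha)-n\,\tilde\eta(\C)$.

\begin{thm}\label{tF}
Let $f:B'\to B$ be a smooth map from a closed oriented Riemannian manifold, such that $X'=f^*X$ has odd dimension. Then
\begin{multline}\label{eF}
\int_{B'}L(TB')\wedge f^*\tilde\rho_\alpha=\rho^{\mathrm{c}}_\alpha(X')-\tau(X';\alpha)+n\,\tau(X';\C)\\
-\eta\big(B';H(Z;\alpha)\big)+n\,\eta\big(B';H(Z;\C)\big).
\end{multline}
Assume moreover that $H(Z;\alpha)$ and $H(Z;\C)$ vanish in degree $\frac12\dim Z$, which is automatic if $\dim Z$ is odd. Then the second line of (\ref{eF}) vanishes, $\tilde\rho_\alpha$ is closed, and its cohomology class is determined by the signatures in the first line.
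\end{thm}
\begin{proof}
Apply (\ref{eDai}) to $X'\to B'$, with $\beta=\alpha$ and with $\beta=\C^n$, and subtract. The left hand side becomes $\rho_\alpha(X')$, which does not depend on $\var$. By Theorem \ref{tB}, it equals $\rho^{\mathrm{c}}_\alpha(X')$. This gives (\ref{eF}).

Make the additional assumption, and let $\beta$ be $\alpha$ or $\C$. Let $\iota$ be the involution of $H(Z;\beta)$ which is $1$ above the middle degree and $-1$ below it. It is flat and orthogonal, and it anticommutes with the fiberwise Hodge star. So it anticommutes with the signature operator of $B'$ with coefficients in $H(Z;\beta)$. The eta invariant of this operator therefore vanishes.

If $\dim Z$ is even, $\iota$ also identifies the two chiral halves of the kernel bundle, together with their connections. So in both parities the kernel does not contribute to the transgression formula for $\tilde\eta(\beta)$ \cite{BC,Dai}. Hence $d\tilde\eta(\beta)$ is $\rk\beta$ times a form independent of $\beta$, and $d\tilde\rho_\alpha=0$.

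If $B'$ is stably parallelizable, the left hand side of (\ref{eF}) is now the value of $[\tilde\rho_\alpha]$ on $f_*[B']$. Such classes span the real homology of $B$, because the stable Hurewicz map is a rational isomorphism. The form $\tilde\rho_\alpha$ has components only in degrees $j$ with $j+\dim Z$ odd. So (\ref{eF}) determines $[\tilde\rho_\alpha]$.
\end{proof}

\begin{rem}
If the fiber has cohomology in the middle degree, the second line of (\ref{eF}) involves flat bundles whose invariant Hermitian form may be indefinite. Our method gives no combinatorial formula for these terms.
\end{rem}

\begin{thebibliography}{99}

\bibitem{AAS} P. Antonini, S. Azzali and G. Skandalis, \emph{Flat bundles, von Neumann algebras and $K$-theory with $\R/\Z$-coefficients}, J. K-Theory 13 (2014), 275--303.

\bibitem{APS2} M. F. Atiyah, V. K. Patodi and I. M. Singer, \emph{Spectral asymmetry and Riemannian geometry. II}, Math. Proc. Cambridge Philos. Soc. 78 (1975), 405--432.

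\bibitem{APS3} M. F. Atiyah, V. K. Patodi and I. M. Singer, \emph{Spectral asymmetry and Riemannian geometry. III}, Math. Proc. Cambridge Philos. Soc. 79 (1976), 71--99.

\bibitem{BG} J. Barge and \'E. Ghys, \emph{Cocycles d'Euler et de Maslov}, Math. Ann. 294 (1992), 235--265.

\bibitem{BC} J.-M. Bismut and J. Cheeger, \emph{$\eta$-invariants and their adiabatic limits}, J. Amer. Math. Soc. 2 (1989), 33--70.

\bibitem{Bo} M. Bohn, \emph{On Rho invariants of fiber bundles}, arXiv:0907.3530.

\bibitem{BM} U. Bunke and X. Ma, \emph{Index and secondary index theory for flat bundles with duality}, in: Aspects of boundary problems in analysis and geometry, Oper. Theory Adv. Appl. 151, Birkh\"auser, 2004, 265--341.

\bibitem{CLM} S. E. Cappell, R. Lee and E. Y. Miller, \emph{On the Maslov index}, Comm. Pure Appl. Math. 47 (1994), 121--186.

\bibitem{Cha} J. C. Cha, \emph{A topological approach to Cheeger--Gromov universal bounds for von Neumann $\rho$-invariants}, Comm. Pure Appl. Math. 69 (2016), 1154--1209.

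\bibitem{CL} J. C. Cha and G. Lim, \emph{Quantitative bordism over acyclic groups and Cheeger--Gromov $\rho$-invariants}, preprint.

\bibitem{CW} S. Chang and S. Weinberger, \emph{On invariants of Hirzebruch and Cheeger--Gromov}, Geom. Topol. 7 (2003), 311--319.

\bibitem{Ch} J. Cheeger, \emph{Analytic torsion and the heat equation}, Ann. of Math. 109 (1979), 259--322.

\bibitem{CG} J. Cheeger and M. Gromov, \emph{Bounds on the von Neumann dimension of $L^2$-cohomology and the Gauss--Bonnet theorem for open manifolds}, J. Differential Geom. 21 (1985), 1--34.

\bibitem{CGT} J. Cheeger, M. Gromov and M. Taylor, \emph{Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds}, J. Differential Geom. 17 (1982), 15--53.

\bibitem{Dai} X. Dai, \emph{Adiabatic limits, nonmultiplicativity of signature, and Leray spectral sequence}, J. Amer. Math. Soc. 4 (1991), 265--321.

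\bibitem{Da} M. W. Davis, \emph{Groups generated by reflections and aspherical manifolds not covered by Euclidean space}, Ann. of Math. 117 (1983), 293--324.

\bibitem{Do} H. Donnelly, \emph{Eta invariants for $G$-spaces}, Indiana Univ. Math. J. 27 (1978), 889--918.

\bibitem{DHK} R. G. Douglas, S. Hurder and J. Kaminker, \emph{Cyclic cocycles, renormalization and eta-invariants}, Invent. Math. 103 (1991), 101--179.

\bibitem{HR} N. Higson and J. Roe, \emph{$K$-homology, assembly and rigidity theorems for relative eta invariants}, Pure Appl. Math. Q. 6 (2010), 555--601.

\bibitem{LW} G. Lim and S. Weinberger, \emph{Bounds on Cheeger--Gromov invariants and simplicial complexity of triangulated manifolds}, arXiv:2301.08870.

\bibitem{Liu} B. Liu, \emph{Functoriality of equivariant eta forms}, J. Noncommut. Geom. 11 (2017), 225--307.

\bibitem{LM1} B. Liu and X. Ma, \emph{Differential $K$-theory and localization formula for $\eta$-invariants}, Invent. Math. 222 (2020), 545--613.

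\bibitem{LM2} B. Liu and X. Ma, \emph{Localization formula for Bismut--Cheeger $\eta$-forms}, arXiv:2611.39671.

\bibitem{LS} W. L\"uck and T. Schick, \emph{Various $L^2$-signatures and a topological $L^2$-signature theorem}, in: High-dimensional manifold topology, World Scientific, 2003, 362--399.

\bibitem{Mu} W. M\"uller, \emph{Analytic torsion and $R$-torsion of Riemannian manifolds}, Adv. Math. 28 (1978), 233--305.

\bibitem{Ne} W. D. Neumann, \emph{Signature related invariants of manifolds. I. Monodromy and $\gamma$-invariants}, Topology 18 (1979), 147--172.

\bibitem{Ra} M. Ramachandran, \emph{Von Neumann index theorems for manifolds with boundary}, J. Differential Geom. 38 (1993), 315--349.

\end{thebibliography}

\end{document}
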